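\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}
\newtheorem{example}{Example}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\tC}{{\tilde C}}
\newcommand{\tF}{{\tilde F}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\Alb}{\operatorname{Alb}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\NS}{\operatorname{NS}}

\title{Abel--Prym curves on abelian fourfolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that the Abel--Prym curve of a four-dimensional Prym variety is,
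up to torsion, algebraically equivalent to a multiple of the cube of the
polarization. Modulo rational equivalence, we describe its class in terms
of lines on a cubic threefold.
\end{abstract}

\section{Introduction}
Let $\tC\to C$ be a double cover of smooth, connected and projective curves
over an algebraically closed field of characteristic different from $2$.
Let $P$ be its Prym variety, of dimension $p$ and with polarization $\xi$,
and let $W\in CH_1(P)$ be the class of the Abel--Prym curve. Then $W$ is
numerically equivalent to $c\,\xi^{p-1}$ for a rational number $c$, and one
can ask if it is algebraically equivalent to this class. This is the
analog for Prym varieties of the question answered by Ceresa \cite{ceresa}
for Jacobians.

If $p\leq 3$, the answer is yes by Beauville's results on the Chow ring
\cite{beauvillechow}. If $p\geq 5$, Fakhruddin \cite[Thm. 4.5]{fakhruddin}
showed that the answer is no for a very general \'etale cover, see also
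\cite[Rem. 2.3]{arap}. He used this cycle to prove that the Griffiths group
of a very general abelian fivefold has infinite rank. To our knowledge the case
$p=4$ has remained open. Here $W-c\,\xi^3$ is the natural candidate for a
non-zero element in the Griffiths group of a very general abelian fourfold,
and Qui\~nones Estrella \cite{quinones} proved that, for covers with four
branch points, it gives a non-zero element in one of S.\ Saito's
higher Griffiths groups.

If $p=4$, we show that
\begin{equation}\label{main}
W\sim c\,\xi^3
\end{equation}
for every double cover, ramified or not (Theorems \ref{etale} and
\ref{ramified}). For an \'etale cover with principal polarization $\theta$
this reads $W\sim\theta^3/3$. Thus Fakhruddin's bound is sharp, and the cycle
of Qui\~nones Estrella is algebraically trivial. As an application, the
Beauville components of a bielliptic curve of genus $5$ vanish modulo algebraic
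equivalence in the same range as those of a trigonal curve, although its
gonality is $4$.

The proof combines two facts. The first is the irreducibility of the fibers
of the Prym map \cite{donagi}, which Arap \cite[Rem. 2.4]{arap} used to see
that the tautological ring of a general Prym fourfold does not depend on the cover.
The second is a relation, modulo rational equivalence, between the three
curves of Donagi's tetragonal construction and the polarization.

If $A$ is a very general principally polarized complex abelian fourfold, then
every cover $x$ with Prym variety $A$ determines a line $l_x$ on a cubic
threefold $V$ attached to $A$ by Donagi. Let $Z(x)$ be the symmetric translate
of $[2]_*W$, and $h$ the hyperplane class of $V$. We construct a homomorphism
with countable kernel on the intermediate Jacobian,
\begin{equation}\label{psi}
\psi: J(V)\to CH_1(A)/\langle\text{products of divisors}\rangle,
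\qquad \psi(3l_x-h^2)=3Z(x)
\end{equation}
(Theorem \ref{cubic}). In particular, \eqref{main} does not hold for rational
equivalence, even modulo products of divisors. We do not determine the full
Griffiths group of $A$.

\medskip

Notation:
All Chow groups have rational coefficients, and $\sim$ denotes algebraic
equivalence. On an abelian variety, $[n]$ is multiplication by $n$, $*$ is the
Pontrjagin product, and polarizations are represented by symmetric divisor
classes. We write $\mathcal R_5$ for the moduli space of connected \'etale
double covers of curves of genus $5$, and $\mathcal A_4$ for that of principally
polarized abelian fourfolds. A complex point of these spaces is very general if
it lies on no proper closed subset defined over $\bar\Q$.

\section{Tetragonal curves}
Let $A$ be an abelian variety of dimension $g$. By \cite{beauvillechow},
$$CH_1(A)=\bigoplus_{s=0}^{g-1}CH_1(A)_{(s)},$$
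where $[n]_*$ acts on $CH_1(A)_{(s)}$ by $n^{s+2}$. The projectors are linear
combinations of the maps $[n]_*$, hence they respect algebraic equivalence.
The Fourier transform identifies $CH_1(A)_{(0)}$ with $\NS(\hat A)_\Q$, so
a numerically trivial element of $CH_1(A)_{(0)}$ is zero.

For a smooth, connected and projective curve $B$, the group
$$R(B)=CH_1(B\times A)$$
is a commutative ring under the Pontrjagin product of the abelian scheme
$B\times A\to B$. Pull-back along a finite map $f:B'\to B$ and push-forward
along a homomorphism $A\to A'$ are ring homomorphisms. We write
$\int_B:R(B)\to CH_1(A)$ for the push-forward, so that
$\int_{B'}f^*=\deg f\cdot\int_B$. For $q\in R(B)$ and a zero-cycle
$\mathfrak d$ on $B$, let $q(\mathfrak d)\in CH_0(A)$ be the image of
$\mathfrak d$ under the correspondence $q$. Then for $b\in CH_1(A)$,
\begin{equation}\label{vertical}
\int_B q\cdot(\mathfrak d\times b)=q(\mathfrak d)*b .
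\end{equation}
Let $R(B)^0$ be the ideal of elements of degree zero on the fibers over $B$.
If $q\in R(B)^0$, then \eqref{vertical} is algebraically trivial.

The graphs of morphisms $u,v:B\to A$ satisfy $[u][v]=[u+v]$ in $R(B)$. By
Deninger and Murre \cite[Thm. 3.1]{dm}, the class of the graph of $[n]$ is a
polynomial in $n$ of degree at most $2g$. The same then holds for
$[u]^n=[n]_*[u]$, and taking finite differences gives $([u]-1)^{2g+1}=0$.
As in \cite{kuennemann} we can therefore define
$$\ell(u)=\log\,[u]\in R(B)^0 .$$
It is additive in $u$, and $[n]_*\ell(u)=n\,\ell(u)$. Expanding
$[u]=\exp\ell(u)$, we get
\begin{equation}\label{component}
(u_*[B])_{(s)}=\frac{1}{(s+2)!}\int_B\ell(u)^{s+2}.
\end{equation}

\begin{lemma}\label{product}
For $q,q'\in R(\PP^1)$ and any point $t\in\PP^1$,
$$\int_{\PP^1}qq'=q(t)*\int_{\PP^1}q'+q'(t)*\int_{\PP^1}q .$$
In particular, this class is algebraically trivial if $q,q'\in R(\PP^1)^0$.
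\end{lemma}

\begin{proof}
By the projective bundle formula, $q=[\PP^1]\times a+[t]\times b$ with $a=q(t)$
and $b=\int q$, and similarly for $q'$. The product is
$[\PP^1]\times(a*a')+[t]\times(a*b'+a'*b)$.
\end{proof}

\begin{example}\label{cvg}
(The theorem of Colombo and van Geemen \cite{cvg})
Let $f:B\to\PP^1$ be separable of degree $d$, let $u:B\to A$, and put
$q_n=f_*\ell(u)^n$. On a Galois closure of $f$, the $q_n$ become the power sums
of $d$ elements. Since pull-back is injective, Newton's identities express $q_n$
for $n>d$ as a polynomial in $q_1,\ldots,q_d$ without constant or linear terms. Hence
$(u_*[B])_{(s)}\sim 0$ for $s\geq d-1$. Proposition \ref{triple} below
is an adaptation of their idea.
\end{example}

Now let $\pi:\tC\to C$ be a double cover with involution $\iota$. Its Prym
variety is $P=(1-\iota)J(\tC)$, and $\xi$ is the restriction of the principal
polarization of $J(\tC)$. The Abel--Prym class $W$ is the push-forward of
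$[\tC]$ along $x\mapsto(1-\iota)(x-x_0)$. To avoid the base point we work with
$$\phi:\tC\to P,\quad \phi(x)=2(x-\iota x),\qquad Z=\phi_*[\tC].$$
Then $\phi\iota=-\phi$, and $Z$ is a translate of $[2]_*W$, so that
$Z_{(s)}\sim 2^{s+2}W_{(s)}$.

\begin{lemma}\label{basic}
We have $Z_{(s)}=0$ for odd $s$, and $Z_{(0)}$ is a non-zero multiple of
$\xi^{p-1}$. If $w:\tC\to A$ satisfies $w\iota=-w$, then there is a
homomorphism $j:P\to A$ with $j\phi=4w$.
\end{lemma}

\begin{proof}
The first statement holds because $[-1]_*Z=Z$. The second can be checked in
homology. The class of $\tC$ in $\bigwedge^2H_1(J(\tC))$ is the inverse of the
polarization form, and $1-\iota$ is twice the orthogonal projection to
$H_1(P)$. Hence the class of $Z$ is a non-zero multiple of the inverse of the form $\xi$,
and so is the class of $\xi^{p-1}$. For the last statement, restrict the
homomorphism $J(\tC)\to A$ induced by $w$ to $P$.
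\end{proof}

If $\pi$ is \'etale, then $\xi=2\theta$ for a principal polarization $\theta$,
and the same computation gives
\begin{equation}\label{zero}
Z_{(0)}=8\,\theta^{p-1}/(p-1)!\,.
\end{equation}

\subsection*{The tetragonal relation}
Assume that the base field is $\C$, that $\pi$ is \'etale, and that
$f:C\to\PP^1$ is simply branched of degree $4$. We recall Donagi's construction
\cite{donagitetra}, \cite[\S 2]{donagi}. The effective divisors
$x_1+\cdots+x_4$ on $\tC$ whose push-forward is a fiber of $f$ form two smooth
connected curves $\tC_1,\tC_2$, each of degree $8$ over $\PP^1$. Two lifts of
a fiber lie on the same curve if they differ in an even number of points.
The involution $\iota$ acts freely on $\tC_i$, and the Prym variety of
$\tC_i\to\tC_i/\iota$ is isomorphic to $(P,\theta)$ as a principally polarized
abelian variety. We call the three covers a tetragonal triple.

If $\End(P)=\Z$, the isomorphisms are unique up to sign. The maps
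$\phi_i:\tC_i\to P$ are then defined up to sign, and the classes
$Z_i=\phi_{i*}[\tC_i]\in CH_1(P)$ are well-defined.

\begin{proposition}\label{triple}
Assume that $\End(P)=\Z$. Then there is a zero-cycle $a$ of degree zero on $P$
such that, in $CH_1(P)$,
$$(Z+Z_1+Z_2)_{(2)}=a*\theta^{p-1}.$$
\end{proposition}

\begin{proof}
Let $Y\to\PP^1$ be the Galois closure of $f\pi$, and $N$ its degree. There are
eight maps $Y\to\tC$ over $\PP^1$, which we write as $x_k,\iota x_k$ for
$1\leq k\leq 4$. Each has degree $N/8$. Put $\ell_k=\ell(\phi x_k)$ and
$p_n=\sum_k\ell_k^n$ in $R(Y)$. Then
\begin{equation}\label{vector}
\int_Yp_n=\frac N2\int_{\tC}\ell(\phi)^n .
\end{equation}
Define $w_i:\tC_i\to P$ by sending a divisor to the sum of the values of $\phi$
at its points. The eight maps $Y\to\tC_i$ over $\PP^1$ also have degree $N/8$.
Their compositions with $w_i$ are the maps $\sum_k\epsilon_k\phi x_k$, where
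$\epsilon$ runs through the set $E_i\subset\{\pm1\}^4$ of sign vectors of one
parity. Hence
\begin{equation}\label{spin}
\int_Y\sum_{\epsilon\in E_i}\Big(\sum_k\epsilon_k\ell_k\Big)^n
=N\int_{\tC_i}\ell(w_i)^n .
\end{equation}

We first compare $w_i$ with $\phi_i$. Since $w_i\iota=-w_i$, Lemma \ref{basic}
and the hypothesis give $\ell(w_i)=c_i\,\ell(\phi_i)$ for some $c_i\in\Q$.
For $n=2$, the integrand on the left of \eqref{spin} is $8p_2$. Thus
\eqref{component} and \eqref{vector} give $c_i^2(Z_i)_{(0)}=4Z_{(0)}$, and
$c_i^2=4$ by \eqref{zero}.

For $n=4$ we use the polynomial identity
$$32\,p_4+\sum_{\epsilon\in\{\pm1\}^4}\Big(\sum_k\epsilon_k\ell_k\Big)^4
=48\,p_2^2,$$
which holds because the sum equals
$16(p_4+6\sum_{k<m}\ell_k^2\ell_m^2)$. Integrating it with \eqref{component},
\eqref{vector}, \eqref{spin} and $c_i^4=16$, we get
\begin{equation}\label{quartic}
16N\cdot 4!\cdot(Z+Z_1+Z_2)_{(2)}=48\int_Yp_2^2 .
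\end{equation}
Let $q=(f\pi)_*\ell(\phi)^2\in R(\PP^1)^0$. The cycle $Y\times_{\PP^1}\tC$ is the
sum of the graphs of the maps $x_k$ and $\iota x_k$, so the pull-back of $q$ to
$Y$ is $2p_2$. As $\int_{\PP^1}q=2Z_{(0)}$, Lemma \ref{product} gives
$$\int_Yp_2^2=\frac N4\int_{\PP^1}q^2=N\,q(t)*Z_{(0)}.$$
Together with \eqref{quartic} and \eqref{zero} this proves the Proposition.
\end{proof}

\begin{remark}
Arap and Varley \cite{arapvarley} determined the relations modulo algebraic
equivalence among the $27$ Abel--Prym curves on a very general abelian fivefold.
On fourfolds, Abel--Prym curves also occur as components of reducible
intersections of translates of the theta divisor, see \cite{bd} and \cite{izadi}.
This gives relations of a similar kind, which we do not use.
\end{remark}

\section{Algebraic equivalence}
From now on $p=4$. By Lemma \ref{basic} we have $Z=Z_{(0)}+Z_{(2)}$, and
\eqref{main} is equivalent to
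$$Z_{(2)}\sim 0 .$$
For a smooth projective scheme over a discrete valuation ring, specialization
from the geometric generic fiber to the geometric special fiber commutes with
products and push-forward, and preserves algebraic equivalence
\cite[\S 20.3]{fulton}. Moreover, algebraic triviality is not affected by an
extension of algebraically closed fields.

The space $\mathcal R_5$ is irreducible, and the Prym map
$\mathcal R_5\to\mathcal A_4$ is dominant. Its fibers are described by the following
result, see \cite[\S 5]{donagi} and also \cite{izadi}.

\begin{theorem}[Donagi]\label{fibers}
For a general $A\in\mathcal A_4(\C)$ there is a smooth cubic threefold $V$, and a
connected \'etale double cover $\tF\to F$ of the Fano surface of lines on $V$,
with the following properties:

1) The fiber $\Phi\subset\mathcal R_5$ over $A$ is a dense open subset of $\tF$.

2) Above a general triple of coplanar lines there are three points of $\Phi$
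which form a tetragonal triple.

3) The rational map $A\mapsto V$ dominates the moduli space of cubic threefolds.
\end{theorem}

In this section we only need that $\Phi$ is irreducible.

\begin{theorem}\label{etale}
For every connected \'etale double cover of a curve of genus $5$ in characteristic
$0$, we have $Z_{(2)}\sim0$ and $W\sim\theta^3/3$.
\end{theorem}

\begin{proof}
By specialization it suffices to treat a very general point
$x\in\mathcal R_5(\C)$. Its Prym variety $A$ is very general, hence
$\End(A)=\Z$, and every $y\in\Phi$ has a well-defined class $Z(y)\in CH_1(A)$.

Choose a finite surjective map $S\to\mathcal R_5$ induced by a family of covers.
The pairs consisting of a point of $S$ and a polarized isomorphism from its Prym
variety to $A$ form a scheme which is finite over $S$, and whose image in
$\mathcal R_5$ is $\Phi$. Since $\Phi$ is irreducible, some irreducible component
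maps onto $\Phi$; let $U$ be a resolution of it. Over $U$ we have a smooth family
of curves with a map $\phi$ to $A$. The classes $Z(y)$ are therefore the fibers
of a single cycle on $U\times A$, and are all algebraically equivalent.

A general curve of genus $5$ has a simply branched map of degree $4$ to $\PP^1$.
Thus $x$ is part of a tetragonal triple $x,x_1,x_2$ in $\Phi$, and by Proposition
\ref{triple},
$$3Z(x)_{(2)}\sim\big(Z(x)+Z(x_1)+Z(x_2)\big)_{(2)}=a*\theta^3\sim0 .$$
The formula for $W$ follows from \eqref{zero}.
\end{proof}

\subsection*{Ramified covers}

\begin{theorem}\label{ramified}
Let $k$ be algebraically closed of characteristic different from $2$. Then
$Z_{(2)}\sim 0$ for every double cover $\tC\to C$ over $k$ whose Prym variety has
dimension $4$.
\end{theorem}

\begin{proof}
Identify the ramification points of $\tC$, if there are any, in pairs. This gives
an irreducible stable curve $X_0$ with normalization $\nu:\tC\to X_0$. Its
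arithmetic genus is $9$ by the Hurwitz formula. The fixed points of $\iota$ on
$X_0$ are the nodes, and the branches at a node are not exchanged. These are the
covers studied by Beauville \cite{beauvilleprym}.

Since $2$ is invertible, the fixed locus of $\iota$ in the versal deformation
space of $X_0$ is smooth (over the Witt vectors if $k$ has positive
characteristic). The parameters of the nodes are invariant, hence they remain part of a
coordinate system on it. We can thus deform $(X_0,\iota)$ to a curve $X$ over a
complete discrete valuation ring with residue field $k$ and fraction field $K$ of
characteristic $0$, given at each node by $uv=\varpi$ and
$\iota(u,v)=(-u,-v)$, with $\varpi$ a uniformizer. Then $X$ is regular, $X_K$ is
smooth, and $\iota$ acts freely on $X_K$.

The semi-abelian scheme $\mathcal J=\Pic^0_X$ is the identity component of the
N\'eron model of $J(X_K)$. The involution acts trivially on the dual graph of
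$X_0$, hence on the toric part of $\mathcal J_0$. The Prym variety of $X_K$
therefore extends to an abelian scheme $\mathcal P$, and its inclusion into
$J(X_K)$ extends to a homomorphism $j:\mathcal P\to\mathcal J$. As $X$ is a regular
surface and $\mathcal P_0$ contains no rational curves, the map $\phi$ of the
generic fiber extends to $X\to\mathcal P$. Let $\phi_0:X_0\to\mathcal P_0$ be its
special fiber. Theorem \ref{etale} and specialization give
$$(\phi_{0*}[X_0])_{(2)}\sim0 .$$
On the smooth locus of $X$, the composition with $j$ is
$x\mapsto\mathcal O(2x-2\iota x)$, because this holds on the generic fiber.
Hence $\nu^*j_0\phi_0\nu$ is the map $\phi$ of $\tC$. The homomorphism
$\nu^*j_0$ has image in $P=\ker(1+\iota)^0$, and we conclude by pushing forward
along it.
\end{proof}

\begin{example}
Take $C$ of genus $3$ with four branch points, so that $\xi$ has type
$(1,2,2,2)$. For a very general cover, Qui\~nones Estrella \cite{quinones} showed
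that $W_{(2)}$ is non-zero in the higher Griffiths group
$\operatorname{Griff}^{3,2}(P)$. By Theorem \ref{ramified}, it is zero in the
ordinary Griffiths group.
\end{example}

A bielliptic curve of genus $5$ has gonality $4$ by the Castelnuovo--Severi
inequality, so Example \ref{cvg} only applies to its components with $s\geq3$.

\begin{corollary}
Let $B$ be a bielliptic curve of genus $5$ over $k$, embedded in its Jacobian. Then
$[B]_{(s)}\sim0$ for all $s\geq2$.
\end{corollary}

\begin{proof}
It remains to treat $s=2$. Let $\pi:B\to E$ be the double cover, $x_0$ a
ramification point, and $\pi(x_0)$ the origin of $E$. Put $u(x)=x-x_0$, $j=2\pi^*:E\to J(B)$
and $v=j\pi$. Then $4u=\phi+v$, and
$$4^4\int_B\ell(u)^4=\sum_{m=0}^4\binom4m\int_B\ell(\phi)^m\ell(v)^{4-m}.$$
The terms with $m$ odd vanish, because $\iota^*$ changes the sign of the integrand.
The term with $m=4$ is algebraically trivial by Theorem \ref{ramified}.
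The decomposition of $\Pic(B\times E)$ shows that a divisor class on which
$[n]_*$ acts by $n^2$ is pulled back from $B$. This applies to $\ell(\pi)^2$, so
that $\ell(v)^2=\mathfrak d\times j_*[E]$ for a zero-cycle $\mathfrak d$ on $B$. The
terms with $m=0,2$ are then algebraically trivial by \eqref{vertical}.
\end{proof}

\section{Rational equivalence}
Let the base field be $\C$. For a principally polarized abelian fourfold
$(A,\theta)$, let
$$D(A)=CH_0(A)*\theta^3\subset CH_1(A)$$
be the span of the translates of $\theta^3$. These translates are the classes
$(\theta+\delta)^3$ with $\delta\in\Pic^0(A)$. If $A$ has Picard number one,
$D(A)$ is therefore the span of all products of three divisors.

In a family of cycles $\Gamma_t$ parametrized by a smooth variety $T$, the
rationally trivial members form a countable union of closed subsets
\cite[\S 3.1]{voisin}. Applying this on $T\times A^m$ to the families
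$\Gamma_t-\sum c_i[a_i]*\theta^3$ with $c_i\in\Q$, and projecting to $T$, we see that
\begin{equation}\label{closed}
\{t\in T\mid \Gamma_t\in D(A)\}\ \text{ is a countable union of closed subsets.}
\end{equation}
In particular, this set is all of $T$ as soon as it contains a dense open subset.

We first check that $Z$ is not a combination of products of divisors. The degeneration
is a variant of those in \cite{fakhruddin} and \cite{quinones}, and the
argument with holomorphic forms goes back to Mumford and Bloch--Srinivas \cite{bs}.

\begin{proposition}\label{nonzero}
For a very general point of $\mathcal R_5$ we have $Z\notin D(P)$.
\end{proposition}

\begin{proof}
Assume the contrary. Membership in $D$ is preserved by specialization and field
extension, so $Z\in D(P)$ for every \'etale cover of a curve of genus $5$ over an
algebraically closed field of characteristic $0$.

Let $B_1,B_2$ be curves of genus $2$, fix $o\in B_2$, and let
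$(y,t)\in S=B_1\times B_2$ with $t\neq o$. Glue $y$ to $o$, and attach an elliptic
curve $E$ at $t$. Take an \'etale double cover $X_0$ of this curve which is trivial
over $B_1\cup B_2$ and connected over $E$. Smooth it over $\C[[\varpi]]$ with
regular total space. Since $X_0$ is of compact type, the Prym variety has good
reduction, namely
$$A_0=J(B_1)\times J(B_2)$$
with the product polarization. As before, $\phi$ specializes to a map
$\phi_0:X_0\to A_0$. For smooth points $x,x'$ on the same component we have
$\phi_0(x)-\phi_0(x')=2(1-\iota)(x-x')$, as one sees by lifting them to sections.
Over $E$ the involution is a translation, so $\phi_0$ is constant there. Up to
translation we conclude that $\phi_{0*}[X_0]=[2]_*(M_{y,t}+[-1]_*M_{y,t})$, where
$$M_{y,t}=(B_1-y)\times\{o-t\}+\{0\}\times(B_2-t).$$
Translations and $[2]_*$ are automorphisms of both $CH_1(A_0)$ and $D(A_0)$. Hence
the fibers of the family $M'=M+[-1]_*M$ over $S$ lie in $D(A_0)$.

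Spreading this out from the geometric generic point, we find a generically finite
map $\rho:S'\to S$ from a smooth projective surface, and a family $\mathfrak a$ of
zero-cycles on $A_0$ parametrized by $S'$, such that
$\rho^*M'-\mathfrak a*\theta^3$ is supported over a curve in $S'$. Consider the induced
maps $H^{3,1}(A_0)\to H^{2,0}(S')$. A cycle supported over a curve induces zero.
The map induced by $\mathfrak a*\theta^3$ factors through contraction with the homology
class of $\theta^3$, which is a multiple of the Lefschetz operator $\Lambda$.
Since $[-1]$ acts trivially on $H^4(A_0)$ and $\rho^*$ is injective, we get
$M^*\alpha=0$ for every primitive class $\alpha\in H^{3,1}(A_0)$.

Choose orthonormal bases $\omega_1,\omega_2$ and $\eta_1,\eta_2$ of the holomorphic
one-forms on $B_1$ and $B_2$. The class
$$\alpha=\omega_1\wedge\eta_1\wedge
(\omega_2\wedge\bar\omega_2-\eta_2\wedge\bar\eta_2)$$
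is primitive. The second component of $M$ does not contribute to $M^*\alpha$,
because $\omega_1$ vanishes on it. The first component is parametrized by
$(x,y,t)\mapsto(x-y,o-t)$. Under this map, $\omega_i$ pulls back to
$\omega_i(x)-\omega_i(y)$, and $\eta_i$ to $-\eta_i(t)$. Integrating over
$x\in B_1$ we obtain
$$M^*\alpha=\pm\Big(\int_{B_1}\omega_2\wedge\bar\omega_2\Big)\,
\omega_1(y)\wedge\eta_1(t)\neq0,$$
a contradiction.
\end{proof}

\subsection*{The cubic threefold}
Let $A$ be very general, and keep the notation of Theorem \ref{fibers}. The
family on $U\times A$ from the proof of Theorem \ref{etale} gives, by push-forward,
division by the degree of $U\to\Phi$, and closure, a cycle on $\tF\times A$. Its
fiber is $Z(x)$ for general $x\in\Phi$, hence for all $x\in\Phi$. It induces a map
$$\zeta:CH_0(\tF)\to CH_1(A)/D(A).$$
By Proposition \ref{triple} and \eqref{zero}, $\zeta$ kills the sum of every
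tetragonal triple.

We need the following facts from Clemens and Griffiths \cite{cg}. The
incidence divisor $I\subset F\times F$ is irreducible. Its fiber $I_l$ over a
general line $l$ is a smooth ample curve, and $I_l\cdot I_m$ has degree $5$. The
classes $I_l-I_{l'}$ generate $\Pic^0(F)$, and the Abel--Jacobi map induces
$\Alb(F)\cong J(V)$. We also use Bloch's theorem \cite[Ex. 1.7]{bloch} that the
Albanese kernel of $F$ is generated by products of two elements of $\Pic^0(F)$.

\begin{lemma}\label{descend}
The map $\zeta$ factors through $CH_0(F)$, and it kills the sum of any three
distinct coplanar lines.
\end{lemma}

\begin{proof}
Let $\lambda$ be the covering involution of $\tF$. For general $l$, the preimage
of $I_l$ in $\tF$ is smooth and ample, hence irreducible. Thus the preimage
$\tilde I\subset\tF\times\tF$ of $I$ is irreducible. Consider the pairs in
$\tilde I$ which are completed to a tetragonal triple by a point above the third
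line in their plane. They form a constructible set, which dominates $I$ by Theorem
\ref{fibers}, and therefore contains a dense open subset of $\tilde I$.

For general $(x,y)\in\tilde I$, all four pairs in
$\{x,\lambda x\}\times\{y,\lambda y\}$ lie in this open set. Only two points lie
above the third line, so the set
$$\{\zeta(x),\zeta(\lambda x)\}+\{\zeta(y),\zeta(\lambda y)\}$$
has at most two elements. In a $\Q$-vector space, the sum of two sets with two
elements has at least three elements. Hence $\zeta(x)=\zeta(\lambda x)$ or
$\zeta(y)=\zeta(\lambda y)$. By \eqref{closed} this is only possible if
$\zeta\lambda=\zeta$, because otherwise we could choose $(x,y)$ such that neither
equality holds. This proves the first statement. The second statement follows for
general triples, and then for all triples by \eqref{closed}.
\end{proof}

\begin{theorem}\label{cubic}
For very general $A$ there is a homomorphism $\psi:J(V)\to CH_1(A)/D(A)$ with
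$\psi(3l-h^2)=3Z(x)$ for every $x\in\Phi$ above a line $l$. Its kernel is countable.
\end{theorem}

\begin{proof}
Two general lines $l,m$ are skew, and they span a hyperplane which cuts out a smooth
cubic surface. In Schl\"afli's notation $a_i,b_i,c_{ij}$ for its $27$ lines we can
assume that $l=a_1$ and $m=b_1$. Then $I_l\cdot I_m=\sum_{j=2}^6c_{1j}$.

We compute with the images of these lines under $\zeta$, using Lemma \ref{descend}.
The tritangent planes $\{a_i,b_j,c_{ij}\}$ show that $d=b_i-a_i$ is independent of $i$,
and that $c_{ij}=-(a_i+a_j+d)$. The plane $\{c_{12},c_{34},c_{56}\}$ then gives
$\sum_ia_i=-3d$. Hence $\sum_jc_{1j}=-4a_1-2d$, that is,
$$\zeta(I_l\cdot I_m)=-2\zeta(l)-2\zeta(m).$$
By \eqref{closed} this holds for all $l,m$. Consequently $\zeta$ kills
$(I_l-I_{l'})\cdot(I_m-I_{m'})$, and by Bloch's theorem it kills the Albanese
kernel. On cycles of degree zero it therefore induces a homomorphism $\psi$ on
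$\Alb(F)\cong J(V)$. If $l_1,l_2,l_3$ are distinct coplanar lines, then
$3l-l_1-l_2-l_3$ maps to the class of $3l-h^2$ in $J(V)$, and to $3Z(x)$ under $\zeta$.

The difference map $F^n\times F^n\to J(V)$ is surjective for large $n$, so
$\ker\psi$ is a countable union of closed subsets by \eqref{closed}. If it were
uncountable, it would contain a curve, and hence a non-zero abelian subvariety. But
$V$ is very general by Theorem \ref{fibers}, and the monodromy group of
cubic threefolds is Zariski dense in $Sp_{10}$ \cite{beauvillemon}, so $J(V)$ is simple.
We would get $\psi=0$. This contradicts Proposition \ref{nonzero}, because $\Phi$
contains very general points of $\mathcal R_5$.
\end{proof}

\begin{remark}
The classes $Z(x)_{(2)}$ are homologically trivial and invariant under $[-1]$, so
their Abel--Jacobi invariants vanish with rational coefficients. The
abelian variety $J(V)$ is thus not detected by the intermediate Jacobian of $A$.
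\end{remark}

\begin{question}
Is the kernel of $\psi$ the torsion subgroup of $J(V)$? Is every curve on a very
general abelian fourfold algebraically equivalent to a rational multiple of $\theta^3$?
\end{question}

\end{document}
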